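\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\hat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Lap}{\Delta}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\param}{\mathbf{c}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\fluct}{\operatorname{fluct}}
\newcommand{\flux}{\operatorname{flux}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
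\newtheorem*{def*}{Definition}
\newtheorem*{eg*}{Examples}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fluctuations under arbitrary confinement]{Fluctuations of the Coulomb gas under arbitrary boundary confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the global fluctuations of the planar determinantal Coulomb gas for an arbitrary confinement at the boundary, and with no smoothness assumption on the boundary. If the droplet is connected and there are no outliers, the centered linear statistics converge to the Gaussian field known from the case of a smooth free boundary. This covers the scale of confinements of Ameur, Kang and Seo, hard edges, droplets with cusps and double points, and plasmas in containers with fractal walls. Under ultraweak confinement the limit is the sum of this field and an independent contribution from the outliers, and for a disconnected droplet a discrete Gaussian term appears. We also prove that Berezin measures converge to harmonic measure. The proofs use no asymptotics near the boundary.
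\end{abstract}

\maketitle

\section{Introduction and main results}

The way in which a Coulomb gas is confined can be read off from the particles near its boundary. In \cite{AKS}, Ameur, Kang and Seo construct a scale of confinements, indexed by a parameter $\param\in(0,\infty]$, and find a different point field at the edge for each value of $\param$. They ask what the confinement does to the global fluctuations of the gas. For a smooth, connected droplet with a free boundary ($\param=1$), the fluctuations are described by a Gaussian free field \cite{RV,AHM3}. For the hard edge ($\param=\infty$) it is stated without proof in \cite{AKMW}, and recalled in \cite{AKS}, that one obtains a different Gaussian field, with Neumann boundary conditions.

We answer this question for centered linear statistics in the determinantal case. The confinement has no effect on the limiting field, not even at a hard edge. Moreover, the regularity of the boundary plays no role. The limit is changed only by a disconnected droplet, or by particles at a macroscopic distance from the droplet, and we describe both effects.

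The existing proofs of fluctuation theorems up to the boundary use its smoothness to invert Ward's identity, to construct a transport map, or to expand orthogonal polynomials. We use instead that a point charge placed outside the droplet changes the correlation kernel by an operator of rank one, whatever the boundary looks like.

\subsection{Basic setup}
We write $\Lap=\partial\dbar$ and $dA=dxdy/\pi$. Given a measurable potential $W_n:\C\to\R\cup\{+\infty\}$, we consider random configurations $\{\zeta_j\}_1^n$ with density proportional to
\[
\prod_{j<k}|\zeta_j-\zeta_k|^2\prod_{j=1}^n e^{-W_n(\zeta_j)}.
\]

Fix a nonempty bounded open set $D\subset\C$ with finitely many components $D_1,\ldots,D_L$, which we call \emph{lobes}. Our only assumption on $\partial D$ is that it has area zero. The closure $S=\overline D$ is the \emph{droplet}. Different lobes may touch each other. Fix also a continuous subharmonic function $V$ on $\C$ such that $V(\zeta)=\log|\zeta|^2+O(1)$ as $\zeta\to\infty$, and such that $V$ is $C^2$-smooth with $\Lap V>0$ in $D$.

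\begin{def*}
The sequence $(W_n)$ is \emph{admissible} if there are a function $W\in C^2(D)$ and a constant $C$ such that, for all large $n$,
\begin{equation}\label{adm}
W_n=nV+W\ \text{ in } D,\qquad W_n\ge nV+\log(1+|\zeta|^2)-C\ \text{ in }\C.
\end{equation}
It is \emph{localized} if, for each neighborhood of $S$, the expected number of particles outside that neighborhood tends to zero.
\end{def*}

Outside $D$ the potential is thus subject to a lower bound only, and it may depend on $n$ in any way.

\begin{eg*}
(a) Let $Q$ be lower semicontinuous, with $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$, and let $\check Q$ be its obstacle function. Suppose that $Q$ is real-analytic and strictly subharmonic near the support $S$ of the equilibrium measure, and that $\check Q<Q$ off $S$. By Sakai's theorem (see \cite{Sa,AKMW}), $\partial S$ consists of finitely many analytic arcs, possibly with cusps and double points. We can take $D=\operatorname{Int}S$ and $V=\check Q$. The potentials
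\[
W_n=n\check Q+n\param\,(Q-\check Q),\qquad 0<\param\le\infty,
\]
of \cite{AKS} are then admissible. They are localized, since for $\param<\infty$ the $1$-point function is at most $Cne^{-n\param(Q-\check Q)}$; see \cite[Lemma 3.3]{AKS}.

(b) For any $D$ as above, let $V(\zeta)$ be the area average of $\log|\zeta-\eta|^2$ over $\eta\in D$. Put $W_n=nV$ in $D$ and $W_n=+\infty$ elsewhere. This is the neutral one-component plasma in the container $D$, which may be a polygon or a snowflake. It is admissible and localized.

(c) Condition the Ginibre ensemble to have no particles in a Jordan domain $\Omega$, where $\overline\Omega$ lies in the open unit disk and $\partial\Omega$ has area zero. A positive fraction of the particles is then pressed against $\partial\Omega$. This ensemble is admissible and localized, with $V$ obtained from $\check Q$ by harmonic replacement in $\Omega$.

(d) The ultraweak confinement $W_n=(n+1)\check Q$ is admissible. In general it is not localized, since particles appear at a macroscopic distance from $S$; see \cite{BG,BGNW}.
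\end{eg*}

Our test functions are real-valued and $C^1$-smooth on the Riemann sphere $\hC$. We put
\[
X_n(f)=\sum_{j=1}^nf(\zeta_j),\qquad \fluct_nf=X_n(f)-\E X_n(f),\qquad \Lambda_n(f)=\log\E\, e^{\fluct_nf}.
\]
Let $\calD(f,g)=\frac14\int_\C\nabla f\cdot\nabla g\,dA$ be the Dirichlet form, and $\calD(f)=\calD(f,f)$. The \emph{Poisson modification} $f^S$ is the continuous function on $\hC$ which equals $f$ on $S$ and is harmonic in $\hC\setminus S$. It exists because $S$ is a finite union of nondegenerate continua. The maximum principle and Dirichlet's principle give
\begin{equation}\label{dir}
\sup|f^S|\le\sup|f|,\qquad \calD(f^S)\le\calD(f),\qquad \calD(f^S,g)=\calD(f^S,g^S).
\end{equation}

\subsection{Gaussian fluctuations}
The following is our main result.

\begin{thm}\label{main}
Suppose that $(W_n)$ is admissible and localized, and that $S$ is connected. Then for each $f\in C^1(\hC)$,
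\[
\lim_{n\to\infty}\Lambda_n(f)=\tfrac12\calD(f^S),\qquad \lim_{n\to\infty}\Var X_n(f)=\calD(f^S).
\]
In particular, $\fluct_nf$ converges in distribution to a centered normal variable with variance $\calD(f^S)$.
\end{thm}

The exterior part of the Dirichlet integral is thus present also at a hard edge. For the hard edge Ginibre ensemble and $f=\re\zeta$ on $S$, the limiting variance is $1/2$, whereas the Dirichlet integral over $S$ alone is $1/4$.

\begin{rmk*}
Theorem \ref{main} is due to Rider and Vir\'ag \cite{RV} for the Ginibre ensemble, and to Ameur, Hedenmalm and Makarov \cite{AHM3} for a real-analytic potential with a free, everywhere regular boundary. Test functions supported in the bulk are treated in \cite{AHM2,Be}. For other temperatures see \cite{BBNY}, which concerns the bulk, and \cite{LS}, which includes a regular free boundary. The recent free energy expansion in \cite{FE} also concerns regular droplets. At hard edges without symmetry, Cronvall and Wennman \cite{CW} have found the microscopic scaling limits along analytic boundaries. We know of no earlier fluctuation theorem for such ensembles which allows a singular boundary or a general confinement. The variance formula agrees with the electrostatic predictions of Jancovici \cite{Ja}.
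\end{rmk*}

\begin{rmk*}
Let $\bfK_n$ be the correlation kernel. If $f$ and $g$ have disjoint supports, Theorem \ref{main} gives
\[
\iint f(\zeta)g(\eta)\,|\bfK_n(\zeta,\eta)|^2\,dA(\zeta)dA(\eta)\to-\calD(f^S,g^S).
\]
So the long-range correlations along the boundary, which are obtained pointwise in \cite{AC1} for an analytic free boundary, hold in the weak sense for all the ensembles in Theorem \ref{main}.
\end{rmk*}

\subsection{Ultraweak confinement}
We next drop the assumption of localization. Write $\calC$ for the space of smooth real functions on $\hC$ which vanish in a neighborhood of $S$. The next theorem says that a particle at a point $\zeta\notin S$ contributes its screened value $(f-f^S)(\zeta)$, and that the rest of $\fluct_nf$ is Gaussian and independent of these particles.

\begin{thm}\label{weak}
Suppose that $(W_n)$ is admissible and that $S$ is connected. For each $f\in C^1(\hC)$ there are $g_k\in\calC$, converging to $f-f^S$ uniformly and in the Dirichlet norm, such that for all $t\in\R$ and $g\in\calC$,
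\begin{equation}\label{indep}
\lim_{k\to\infty}\limsup_{n\to\infty}\Big|\Lambda_n\big(t(f-g_k)+g\big)-\tfrac12t^2\calD(f^S)-\Lambda_n(g)\Big|=0.
\end{equation}
Suppose in addition that the particles outside $S$ converge in distribution to a point field $\Xi$ on $\hC\setminus S$. Then the centered sums of $g_k$ over $\Xi$ converge in $L^2$ to a random variable $Y(f)$, and $\fluct_nf$ converges in distribution to $Z+Y(f)$, where $Z$ is centered normal with variance $\calD(f^S)$ and is independent of $\Xi$.
\end{thm}

For the ultraweak Ginibre ensemble, $\Xi$ is the Bergman point field of the exterior disk, by a theorem of Butez and Garc\'ia-Zelada \cite{BG}.

\subsection{Further results}
Let $S_1,\ldots,S_d$ be the components of $S$. Choose $e_j\in C^\infty(\hC)$ equal to $1$ near $S_j$ and to $0$ near $S\setminus S_j$, and let $N_j$ be the number of particles in a small fixed neighborhood of $S_j$. Define
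\[
\flux f=\big(\calD(f^S,e_j^S)\big)_{j=1}^d,\qquad \Gamma=\big(\calD(e_j^S,e_k^S)\big)_{j,k=1}^d .
\]
Since $\sum e_j^S=1$, the vector $\flux f$ lies in the hyperplane $H=\{x\in\R^d:\sum x_j=0\}$. The matrix $\Gamma$ is positive definite on $H$, and $\Gamma^{-1}$ denotes its inverse there.

\begin{thm}\label{several}
Suppose that $(W_n)$ is admissible and localized.
\begin{enumerate}[label=(\roman*)]
\item There are vectors $x_n\in\R^d$ with coordinate sum $n$ such that the law of $N=(N_1,\ldots,N_d)$ is within total variation distance $o(1)$ of the law on $\{\nu\in\Z^d:\sum\nu_j=n\}$ with weights proportional to
\[
\exp\big\{-\tfrac12(\nu-x_n)\cdot\Gamma^{-1}(\nu-x_n)\big\}.
\]
\item Given $f\in C^1(\hC)$, put $\lambda=\Gamma^{-1}\flux f$ and $f_0=f-\sum\lambda_je_j$. Then $X_n(f)=X_n(f_0)+\lambda\cdot N$ with probability tending to $1$. The variable $\fluct_nf_0$ is asymptotically independent of $N$, and asymptotically normal with variance $\calD(f^S)-\lambda\cdot\Gamma\lambda$.
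\end{enumerate}
\end{thm}

For a localized ensemble, the limiting field is therefore Gaussian if and only if $S$ is connected. Discrete Gaussian laws are familiar from multi-cut ensembles on the line \cite{Sh}. In the plane they were found for certain regular free boundaries in \cite{ACC,AC2}.

Finally, let $\mathbf k_n$ be the reproducing kernel for the polynomials of degree less than $n$ in $L^2(e^{-W_n})$. The \emph{Berezin measure} rooted at $a\in\C$ is
\[
dB_{n,a}(\zeta)=\frac{|\mathbf k_n(\zeta,a)|^2}{\mathbf k_n(a,a)}\,e^{-W_n(\zeta)}\,dA(\zeta).
\]
We also put $dB_{n,\infty}=|p_{n-1}|^2e^{-W_n}dA$, where $p_j$ is the orthonormal polynomial of degree $j$.

\begin{thm}\label{berezin}
Under the assumptions of Theorem \ref{main}, for each $a\in\hC\setminus S$ the measures $B_{n,a}$ converge weakly to the harmonic measure of $\hC\setminus S$ at $a$.
\end{thm}

This convergence was studied for the Ginibre ensemble in \cite{AHM1}, and proved for analytic free boundaries by Hedenmalm and Wennman \cite{HW1,HW2}.

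\subsection{Plan of this paper}
Section \ref{sec:prel} contains some general estimates. In Section \ref{sec:bulk} we compute the response of the gas to a smooth charge inserted in $D$, and find that it does not involve the boundary. The main step is taken in Section \ref{sec:sweep}. There we show that a charge outside $S$ can be swept into $D$ at an arbitrarily small cost in variance. The theorems are deduced in Section \ref{sec:proofs}.

Three of our tools are borrowed. Perturbing the potential by the test function is Johansson's method \cite{Jo}. Bounding variances by H\"ormander's estimate is an idea of Berman \cite{Be}. Extending a limit theorem from a special class of test functions by a variance bound is common on the line; see for instance \cite{BD}.

\subsection{Index of notation}
$\calP_n$: polynomials of degree less than $n$; $\Pi$: orthogonal projection of $L^2(e^{-W_n})$ onto $\calP_n$; $P$: orthogonal projection of $L^2(dA)$ onto $e^{-W_n/2}\calP_n$, with kernel $\bfK_n$.

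For operators, $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle_2$ are the Hilbert--Schmidt norm and inner product. For functions, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(e^{-W_n})$.

$s_n(f)$: standard deviation of $X_n(f)$; $\Cov(f,g)$: covariance of $X_n(f)$ and $X_n(g)$; $\osc h=\sup h-\inf h$. A superscript $h$ refers to the ensemble in the \emph{tilted} potential $W_n-h$. We often omit the subscript $n$.

\section{Some preliminaries}\label{sec:prel}

From now on $(W_n)$ is admissible, and $n$ is large. Localization is not used before Section \ref{sec:proofs}.

\subsection{Tilting}
The process is determinantal with projection kernel $\bfK_n$. Hence $\E X(f)=\tr(fP)$ and
\begin{equation}\label{cov}
\begin{split}
\Cov(f,g)&=\tr\big(Pf(1-P)gP\big)\\
&=\frac12\iint\big(f(\zeta)-f(\eta)\big)\big(g(\zeta)-g(\eta)\big)|\bfK_n(\zeta,\eta)|^2\,dA(\zeta)dA(\eta)
\end{split}
\end{equation}
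for bounded $f,g$. We extend $\Cov$ bilinearly to complex functions, so that $\Cov(\bar F,F)=\|(1-P)FP\|_2^2$.

\begin{lem}\label{tilt}
Let $f,h,r$ be bounded real functions.
\begin{enumerate}[label=(\roman*)]
\item $e^{-\osc h}s(f)^2\le s^h(f)^2\le e^{\osc h}s(f)^2$, and $\bfK_n^h(\zeta,\zeta)\le e^{\osc h}\bfK_n(\zeta,\zeta)$.
\item $\E^hX(f)-\E X(f)=\int_0^1\Cov^{th}(h,f)\,dt$. In particular,
\[
|\E^hX(f)-\E X(f)|\le e^{\osc h}s(h)s(f),\qquad \E^hX(h)-\E X(h)\ge e^{-\osc h}s(h)^2.
\]
\item $|\Lambda(f+r)-\Lambda(f)|\le e^{\osc f+\osc r}\,s(r)\,\big(s(f)+s(r)\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{cov}, $s(f)$ is the Hilbert--Schmidt norm of the map $p\mapsto fp$ from $\calP_n$ to the quotient $L^2(e^{-W_n})/\calP_n$. The tilt changes squared norms in both spaces by factors between $e^{\inf h}$ and $e^{\sup h}$. This gives the first claim in (i). The second follows from $\bfK_n(\zeta,\zeta)=\sup_p|p(\zeta)|^2e^{-W_n(\zeta)}/\|p\|^2$. For (ii), differentiate $\E^{th}X(f)$ in $t$ and use (i). For (iii), apply (ii) to $\frac d{dt}\Lambda(f+tr)=\E^{f+tr}X(r)-\E X(r)$.
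\end{proof}

Note that a tilt by $h\in C^\infty(\hC)$ preserves admissibility. By (i) it also preserves localization. We will integrate limits over a tilting parameter several times, and the lemma then justifies dominated convergence.

\subsection{Estimates in the bulk}

\begin{lem}\label{horm}
For each compact $E\subset D$ there is a constant $C$ with the following property. If $h\in C^1(\C)$, $h=O(|\zeta|^{n-1})$ at infinity and $\supp\dbar h\subset E$, then
\[
\|(1-\Pi)h\|^2\le\frac Cn\int_E|\dbar h|^2e^{-W_n}\,dA.
\]
\end{lem}

\begin{proof}
Put $\psi=nV+\log(1+|\zeta|^2)$. H\"ormander's theorem \cite[Section 4.2]{Ho} gives a solution of $\dbar v=\dbar h$ with
\[
\int_\C|v|^2e^{-\psi}\,dA\le\int_E\frac{|\dbar h|^2}{\Lap\psi}\,e^{-\psi}\,dA.
\]
(The theorem is stated for smooth strictly subharmonic weights. We mollify $V$ and take a weak limit of the solutions.) The entire function $h-v$ belongs to $L^2(e^{-\psi})$, and $e^{-\psi}\asymp|\zeta|^{-2n-2}$ at infinity. Hence $h-v\in\calP_n$. It remains to note that $W_n\ge\psi-C$ everywhere, while on $E$ we have $|W_n-\psi|\le C$ and $\Lap\psi\ge n/C$.
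\end{proof}

\begin{lem}\label{apriori}
\begin{enumerate}[label=(\roman*)]
\item We have $s_n(f)\le C\|f\|_{C^1(\hC)}$, with $C$ independent of $n$ and $f$.
\item We have $\bfK_n(\zeta,\zeta)/n\to\Lap V(\zeta)$ locally uniformly in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take three disjoint closed disks in $D$, with centers $a_i$. Let $F_i$ be smooth and equal to $1/(\zeta-a_i)$ outside the $i$-th disk. By Lemma \ref{horm},
\[
\Cov(\bar F_i,F_i)=\sum_{j<n}\|(1-\Pi)F_ip_j\|^2\le C.
\]
Any two points $\zeta,\eta$ lie outside one of the disks. For that index $i$, the chordal distance between them is at most $C|F_i(\zeta)-F_i(\eta)|$. Now use the double integral in \eqref{cov}.

(ii) The argument is standard, cf.\ \cite{AHM1,Be}. Fix a large $R$, and let $a$ vary in a compact subset of $D$. By Taylor's formula there is a holomorphic quadratic polynomial $q$ such that
\[
W_n(\zeta)=\re q(\zeta)+n\Lap V(a)|\zeta-a|^2+o(1),\qquad |\zeta-a|\le R/\sqrt n.
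\]
The mean value inequality for $|pe^{-q/2}|^2$ gives
\[
\bfK_n(a,a)\le(1+o(1))\,n\Lap V(a)\big/\big(1-e^{-R^2\Lap V(a)}\big).
\]
Conversely, put $h=\chi(\sqrt n(\zeta-a)/R)\,e^{q/2}$, where $\chi$ is a cut-off function supported in the unit disk and equal to $1$ on $\{|z|\le1/2\}$. Then $\|h\|^2\le(1+o(1))/(n\Lap V(a))$, and $\|h-\Pi h\|^2\le C/(nR^2)$ by Lemma \ref{horm}. Since $h-\Pi h$ is holomorphic near $a$, the mean value inequality gives $|(h-\Pi h)(a)|^2e^{-W_n(a)}\le C/R^2$. Testing with $\Pi h$ and letting $R\to\infty$, we obtain the lower bound.
\end{proof}

The next lemma shows that $(1-\Pi)h$ is given, to leading order, by a local expression.

\begin{lem}\label{local}
Let $O$ be open with compact closure in $D$, let $b\in C_c^\infty(O)$, and let $\eps>0$. Choose $\theta\in C_c^\infty(O)$ with $|\theta\Lap V-b|\le\eps$. Suppose that $p$ is a polynomial and that $h\in C^1(\C)$ satisfies $\dbar h=bp$ and $h=O(|\zeta|^{n-1})$. Then for $n\ge n_0$, with $n_0$ independent of $p$ and $h$,
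\[
(1-\Pi)h=Mp+\rho,\qquad Mp:=-\frac1n\,e^{W_n}\partial\big(\theta pe^{-W_n}\big),
\]
where $\rho\perp\calP_n$ and
\[
\|\rho\|^2\le\frac{C\eps^2}n\int_O|p|^2e^{-W_n}\,dA.
\]
The constant $C$ does not depend on $\eps$.
\end{lem}

\begin{proof}
An integration by parts shows that $Mp\perp\calP_n$. Hence $\rho=(1-\Pi)(h-Mp)$. Write $\nabla_np=\partial p-p\,\partial W_n$. Then $Mp=-(\theta\nabla_np+p\,\partial\theta)/n$ and $\dbar\nabla_np=-p\Lap W_n$, so
\[
\dbar(h-Mp)=(b-\theta\Lap V)p+\frac1n\big(\dbar\theta\,\nabla_np+p\Lap\theta-\theta p\Lap W\big).
\]
Let $\chi\in C_c^\infty(O)$ be real and equal to $1$ on $\supp\theta$. Since $\overline{\nabla_np}\,e^{-W_n}=\dbar(\bar pe^{-W_n})$,
\[
\int\chi^2|\nabla_np|^2e^{-W_n}dA=\int\chi^2|p|^2\Lap W_n\,e^{-W_n}dA-2\int\chi\,\dbar\chi\,\nabla_np\;\bar p\,e^{-W_n}dA.
\]
By the Cauchy--Schwarz inequality, the left side is $O(n)\int_O|p|^2e^{-W_n}dA$. Therefore
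\[
\|\dbar(h-Mp)\|^2\le\big(2\eps^2+O(1/n)\big)\int_O|p|^2e^{-W_n}dA,
\]
and Lemma \ref{horm} finishes the proof.
\end{proof}

\section{Insertion of charges in the bulk}\label{sec:bulk}

A \emph{bulk potential} is a smooth real function $U$ on $\C$ such that $\Lap U$ has compact support in $D$ and $U-m\log|\zeta|^2$ is bounded near infinity, where $m=\int\Lap U\,dA$ is the \emph{total charge}. The numbers $\int_{D_i}\Lap U\,dA$ are the \emph{charges} of $U$. We shall use three classes
\[
\calU_0\subset\calU_\Z\subset\calU\subset C^\infty(\hC).
\]
Here $\calU$ consists of the bulk potentials of total charge zero. Such a function belongs to $\calU_\Z$ if all its charges are integers, and to $\calU_0$ if they all vanish. For $u\in\calU$ we have $u^S=u$ and $\calD(u,f)=-\int f\Lap u\,dA$.

\begin{lem}\label{neutral}
If $u\in\calU_0$ and $f\in C^\infty(\hC)$, then $\Cov(u,f)\to\calD(u,f)$.
\end{lem}

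\begin{proof}
Each lobe is connected, and $\Lap u$ has integral zero over it. Thus $\Lap u$ is the divergence of a smooth vector field with compact support in $D$. In complex notation, $\Lap u=2\re\partial b$ with $b\in C_c^\infty(D)$. Let $F(\zeta)=\int b(\eta)(\zeta-\eta)^{-1}dA(\eta)$. Then $\dbar F=b$, and $u-2\re F$ is bounded and harmonic, hence constant. By \eqref{cov},
\[
\Cov(u,f)=2\re\sum_{j<n}\big\langle(1-\Pi)Fp_j,\,fp_j\big\rangle.
\]
We apply Lemma \ref{local} to $h=Fp_j$. The remainders $\rho_j$ are orthogonal to $\calP_n$ and satisfy $\sum\|\rho_j\|^2\le C\eps^2$. They therefore contribute at most $C\eps\,s_n(f)=O(\eps)$. For the main terms, we integrate by parts and use Lemma \ref{apriori}(ii):
\[
\sum_{j<n}\langle Mp_j,fp_j\rangle=\frac1n\int\theta\,\partial f\,\bfK_n(\zeta,\zeta)\,dA\to\int\theta\,\partial f\,\Lap V\,dA=\int b\,\partial f\,dA+O(\eps).
\]
Finally, $2\re\int b\,\partial f\,dA=-\int f\Lap u\,dA$.
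\end{proof}

If $U$ is a bulk potential of total charge $m\in\Z$, we let $\E^U$ refer to the ensemble of $n-m$ particles in the potential $W_n-U$. Since $mV-U$ is bounded, these potentials form an admissible sequence when indexed by the number of particles.

By a \emph{unit charge} in a closed disk $B\subset D$ with center $a$, we mean a smooth real function $\ell$ which equals $\log|\zeta-a|^2$ outside $B$. It is a bulk potential of total charge $1$.

\begin{lem}\label{unit}
If $\ell$ is a unit charge in $B$, and if $f\in C^\infty(\hC)$ vanishes near $B$, then $\E^\ell X(f)-\E X(f)\to0$.
\end{lem}

\begin{proof}
Let $P'$ be the orthogonal projection of $L^2(dA)$ onto
\[
\gamma\,e^{(\ell-W_n)/2}\,\calP_{n-1},\qquad \gamma=\frac{\zeta-a}{|\zeta-a|}.
\]
As $\gamma$ is unimodular, $\E^\ell X(f)=\tr(fP')$. Outside $B$ we have $\gamma e^{\ell/2}=\zeta-a$.

Choose a smooth real function $\chi$ which vanishes near $B$, equals $1$ on $\supp f$, and has gradient supported in an open annulus $O$. We take $\overline O\subset D$ disjoint from $B$ and from $\supp f$. Since $\chi f=f$,
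\begin{align*}
\tr(fP)&=\tr(\chi P'fP)+\big\langle(1-P')fP,\,(1-P')\chi P\big\rangle_2,\\
\tr(fP')&=\tr(\chi PfP')+\big\langle(1-P)fP',\,(1-P)\chi P'\big\rangle_2 .
\end{align*}
The first terms on the two right-hand sides are complex conjugates, and the left-hand sides are real. So it suffices to show that both inner products tend to zero.

For $p\in\calP_n$ we have
\[
\chi\,pe^{-W_n/2}=\gamma e^{(\ell-W_n)/2}\,h,\qquad h=\frac{\chi p}{\zeta-a}=O(|\zeta|^{n-2}),\qquad \dbar h=\frac{\dbar\chi}{\zeta-a}\,p.
\]
We apply Lemmas \ref{horm} and \ref{local} to the ensemble with the unit charge. The first gives $\|(1-P')\chi P\|_2\le C$. The second gives $(1-P')\chi P=A+R$, where the functions in the range of $A$ are supported in $O$, while $P'R=0$ and $\|R\|_2\le C\eps$. As $fA=0$, the first inner product equals $\langle(1-P')fP,R\rangle_2$. From $fP=\chi PfP+\chi(1-P)fP$ we get
\[
\|(1-P')fP\|_2\le\|(1-P')\chi P\|_2\sup|f|+s_n(f)\sup|\chi|\le C.
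\]
The first inner product is thus $O(\eps)$ for large $n$, and $\eps$ is arbitrary. The second is treated in the same way, with $h=\chi\cdot(\zeta-a)p$ for $p\in\calP_{n-1}$.
\end{proof}

\begin{thm}\label{insert}
Let $U$ be a bulk potential with integer charges. Then for each $f\in C^\infty(\hC)$,
\[
\E^UX(f)-\E X(f)\to-\int f\Lap U\,dA.
\]
\end{thm}

\begin{proof}
For $U\in\calU_0$ this follows from Lemma \ref{tilt}(ii) and Lemma \ref{neutral}, applied to the tilts by $tU$.

Next let $U=\ell$ be a unit charge in $B$. Take a unit charge $\ell'$ in a disk $B'$ which lies in the same lobe and is disjoint from $B$. Write $f=f_1+f_2$, where $f_1$ vanishes near $B$ and $f_2$ vanishes near $B'$. Lemma \ref{unit} gives the assertion for $f_1$, and it shows that $\E^{\ell'}X(f_2)-\E X(f_2)\to0$. Since $\ell-\ell'\in\calU_0$, the first case gives
\[
\E^\ell X(f_2)-\E^{\ell'}X(f_2)\to-\int f_2\,\Lap(\ell-\ell')\,dA=-\int f_2\Lap\ell\,dA.
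\]

The case $U=-\ell$ follows by starting from the potential $W_n+\ell$ with $n+1$ particles. A general $U$ is a sum of an element of $\calU_0$ and finitely many functions $\pm\ell$, and we insert these one at a time.
\end{proof}

We record three consequences. For $u\in\calU_0$, integrating Lemma \ref{neutral} twice along the tilts by $tu$ gives
\begin{equation}\label{gauss0}
\Lambda_n(u)\to\tfrac12\calD(u),\qquad s_n(u)^2\to\calD(u).
\end{equation}
For $u\in\calU_\Z$ and $f\in C^\infty(\hC)$,
\begin{equation}\label{shift}
\Lambda_n(f+u)-\Lambda_n(f)-\Lambda_n(u)=\int_0^1\big(\E^{tf+u}X(f)-\E^{tf}X(f)\big)\,dt\to\calD(u,f).
\end{equation}
Finally, Theorem \ref{insert} with $U=f=u$, together with Lemma \ref{tilt}(ii), gives
\begin{equation}\label{intvar}
\limsup_{n\to\infty}s_n(u)^2\le e^{\osc u}\,\calD(u),\qquad u\in\calU_\Z.
\end{equation}

\section{Sweeping of exterior charges}\label{sec:sweep}

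For $r\in C^1(\hC)$ we define the norm
\[
\|r\|_*=\sup|r|+\calD(r)^{1/2}+\limsup_{n\to\infty}s_n(r).
\]
By Lemma \ref{apriori}, $\|r\|_*\le C\|r\|_{C^1(\hC)}$. Our aim is to prove that $\calU+\calC$ is dense in this norm. We fix a unit charge $\ell_i$ in each lobe $D_i$.

\subsection{One exterior charge}
The remainder $r$ in the next lemma is essentially a truncated Green's function. It is uniformly small, but its gradient on $\partial S$ is not, so Lemma \ref{apriori} does not show that its variance is small.

\begin{lem}\label{sweep}
Let $a\in\C\setminus S$. For each integer $m\ge1$ there are $u\in\calU$ and $r\in C^\infty(\hC)$ such that
\[
\log|\zeta-a|^2-\ell_1=u+r\quad\text{near }S,\qquad \|r\|_*\le C/\sqrt m,
\]
where $C$ is independent of $m$.
\end{lem}

\begin{proof}
We first construct a Green's function which is small on $S$. Let $E$ be a union of nondegenerate continua, one in each lobe. Let $G_E$ be Green's function for $\hC\setminus E$ with pole at $a$, normalized by $G_E=-\log|\zeta-a|^2+O(1)$ near $a$, and extended by zero to $\hC$. It is continuous and subharmonic off $a$.

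As the continua increase to exhaust the lobes, $G_E$ decreases to a function which is subharmonic off $a$ and vanishes in $D$. A connected set with more than one point is non-thin at each point of its closure \cite[Theorem 3.8.3]{Ra}. So the limit vanishes on $S$. By Dini's theorem we can fix $E$ such that $G_E\le1/m$ on $S$.

The function $G_E+\log|\zeta-a|^2$ is continuous and subharmonic on $\C$, and its Riesz measure is a probability measure on $E$. A radial mollification on a small enough scale turns it into a subharmonic bulk potential $U_0$ of total charge $1$, with
\[
U_0-\log|\zeta-a|^2\ge0\ \text{ in }\C,\qquad U_0-\log|\zeta-a|^2\le2/m\ \text{ on }S.
\]
Choose $\tau_i\in[0,1)$ such that
\[
U=mU_0+\sum_{i=2}^L\tau_i(\ell_i-\ell_1)
\]
has integer charges, and put $G=U-m\log|\zeta-a|^2$. For a constant $C_0$ independent of $m$,
\begin{equation}\label{Gbounds}
G\ge-C_0\ \text{ in }\C,\qquad G\le C_0\ \text{ on }S,\qquad \int|\Lap U|\,dA\le m+C_0.
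\end{equation}
Let $\Phi$ be a smooth function with $0\le\Phi'\le1$, such that $\Phi(x)=x$ for $x\le C_0+1$ and $\Phi$ is constant for $x\ge C_0+2$. Put
\[
R=\Phi(G)\in C^\infty(\hC),\qquad C_1=C_0+2.
\]
Then $|R|\le C_1$, and $R=G$ near $S$. The identity in the lemma therefore holds with $u=U/m-\ell_1$ and $r=-R/m$. It remains to prove that
\begin{equation}\label{goal}
\calD(R)\le Cm,\qquad \limsup_{n\to\infty}s_n(R)^2\le Cm.
\end{equation}

Since $(\Phi')^2\le\Phi'$, Green's formula gives
\[
\calD(R)\le\calD(R,G)=mR(a)-\int R\Lap U\,dA\le C_1(2m+C_0).
\]

To bound the variance, we estimate from both sides the change in the expectation of $X(R)$ when the $n$-particle ensemble is tilted by $-G$. We perform this tilt in two steps. The first step is a tilt by $-R$, and Lemma \ref{tilt}(ii) gives
\[
\E^{-R}X(R)\le\E X(R)-e^{-2C_1}s_n(R)^2.
\]
The second step is a tilt by $-(G-R)$. For $T>0$, both $R$ and $\min(G-R,T)$ are nondecreasing functions of $G$. By the double integral in \eqref{cov}, their covariance is nonnegative in every determinantal ensemble with a projection kernel. By Lemma \ref{tilt}(ii), a further tilt by $-\min(G-R,T)$ can only decrease the expectation of $X(R)$. Since $G-R\ge0$, we may let $T\to\infty$ with $n$ fixed. We obtain
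\begin{equation}\label{upper}
\E^{-G}X(R)\le\E X(R)-e^{-2C_1}s_n(R)^2.
\end{equation}

On the other hand, $e^{-W_n-G}=|\zeta-a|^{2m}e^{-W_n-U}$. Up to a unimodular factor, the ensemble tilted by $-G$ therefore corresponds to the space
\[
(\zeta-a)^m\,e^{-(W_n+U)/2}\,\calP_n\ \subset\ e^{-(W_n+U)/2}\,\calP_{n+m}.
\]
The larger space corresponds to $\E^{-U}$, and the codimension is $m$. The two projections thus differ by a projection of rank $m$, whence
\[
\E^{-G}X(R)\ge\E^{-U}X(R)-C_1m.
\]
By Theorem \ref{insert} and \eqref{Gbounds},
\[
\E^{-U}X(R)-\E X(R)\to\int R\Lap U\,dA\ge-C_1(m+C_0).
\]
Comparing with \eqref{upper}, we find that $\limsup s_n(R)^2\le e^{2C_1}C_1(2m+C_0)$. This proves \eqref{goal}.
\end{proof}

\subsection{Touching lobes}
Charge can be moved between two lobes at an arbitrarily small cost if the lobes touch.

\begin{lem}\label{touch}
Suppose that $i\ne j$ and $\overline{D_i}\cap\overline{D_j}\ne\emptyset$. Then there are functions $w\in\calU_\Z$ with $\|w\|_*$ arbitrarily small, having charge $-1$ in $D_i$, charge $1$ in $D_j$, and charge $0$ in the other lobes.
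\end{lem}

\begin{proof}
Let $p$ be a common boundary point, and fix a small $t_0>0$. For each $\delta\in(0,t_0)$ there are continua $E_i\subset D_i$ and $E_j\subset D_j$ which both meet all the circles $|\zeta-p|=t$ with $\delta<t<t_0$. Let $h$ be continuous on $\hC$, equal to $1$ on $E_i$ and to $0$ on $E_j$, and harmonic elsewhere. By Green's formula, the measure $\Lap h\,dA$ has mass $-\calD(h)$ on $E_i$ and mass $\calD(h)$ on $E_j$.

On each of the circles, $h$ takes both values $0$ and $1$. The Cauchy--Schwarz inequality then gives $\calD(h)\ge c\log(t_0/\delta)$ with an absolute constant $c>0$. Let $w$ be a mollification of $h/\calD(h)$ on a small scale. It has the required charges, and both $\sup|w|$ and $\calD(w)$ are at most $1/\calD(h)$. Now use \eqref{intvar} and let $\delta\to0$.
\end{proof}

\subsection{The approximation theorem}

\begin{thm}\label{approx}
Let $f\in C^1(\hC)$ and $\eps>0$. Then
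\[
f=u+g+r,\qquad u\in\calU,\quad g\in\calC,\quad \|r\|_*<\eps.
\]
If $\flux f\in\Z^d$ we can take $u\in\calU_\Z$, and if $\flux f=0$ we can take $u\in\calU_0$. For each such decomposition,
\begin{equation}\label{close}
\sup|u-f^S|\le\eps,\qquad \calD(u-f^S)\le\eps^2.
\end{equation}
\end{thm}

\begin{proof}
The bounds \eqref{close} follow from \eqref{dir}, because $u-f^S=-r^S$.

To find a decomposition we may assume that $f$ is smooth. After subtracting an element of $\calC$, we may also assume that $f$ has compact support in $\C$. Put $v_a(\zeta)=\log|\zeta-a|^2-\ell_1(\zeta)$. Since $\int\Lap f\,dA=0$,
\[
f(\zeta)=\int v_a(\zeta)\,\Lap f(a)\,dA(a).
\]
Let $\chi_0$ be a smooth function with $0\le\chi_0\le1$, which equals $1$ near $\partial D$ and whose support has area less than $\delta$. (This is the only place where we use that $\partial D$ has area zero.) Write $1-\chi_0=\chi_1+\chi_2$, where $\chi_1$ is supported in $D$ and $\chi_2$ in $\C\setminus S$. Inserting these functions in the integral, we get $f=f^{(0)}+f^{(1)}+f^{(2)}$, with all three terms in $C^\infty(\hC)$.

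The term $f^{(1)}$ belongs to $\calU$. The integral of $|\zeta-a|^{-1}$ over a set of area $\delta$ is $O(\sqrt\delta)$. Hence $f^{(0)}$ has $C^1$-norm $O(\sqrt\delta)$ on a large disk, and by harmonicity on all of $\hC$.

For the last term, take $\chi\in C_c^\infty(\C)$ equal to $1$ near $S$, with support disjoint from that of $\chi_2$. Then $(1-\chi)f^{(2)}\in\calC$. Using Riemann sums, we see that $\chi f^{(2)}$ is a $C^1$-limit of finite linear combinations of functions $\chi v_a$ with $a\notin\supp\chi$. By Lemma \ref{sweep}, each such $\chi v_a$ lies in the closure of $\calU+\calC$ with respect to $\|\cdot\|_*$. This proves the first assertion.

Now suppose that $\flux f\in\Z^d$, and start from a decomposition with $\|r\|_*<\eps'$. We have $\flux g=0$ and $\flux r=O(\eps')$. The $j$-th coordinate of $\flux u$ is minus the sum of the charges of $u$ in the lobes contained in $S_j$. Adding to $u$ a combination of the functions $\ell_i-\ell_1$ with coefficients $O(\eps')$, we can thus arrange that $\flux u=\flux f$.

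Any two lobes in $S_j$ are joined by a chain of touching lobes. By adding real multiples of the functions in Lemma \ref{touch}, we can move all the charge of $u$ in $S_j$ to a single lobe. The coefficients depend only on the charges of $u$, so this changes $u$ by as little as we please in the norm $\|\cdot\|_*$. The new function $u$ belongs to $\calU_\Z$, and it belongs to $\calU_0$ if $\flux f=0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

In a decomposition from Theorem \ref{approx} with $\eps\le1$, the functions $u$ and $g$ are bounded in terms of $\sup|f|$ alone, by \eqref{close}. The exponential factors in Lemma \ref{tilt}(iii) therefore stay bounded as $\eps\to0$. Note also that $\flux f=0$ for all $f$ when $S$ is connected.

\subsection{Connected droplets}
We first treat localized ensembles, allowing for the moment several components.

\begin{lem}\label{master}
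Suppose that $(W_n)$ is localized, and let $h\in C^1(\hC)$.
\begin{enumerate}[label=(\roman*)]
\item If $\flux h=0$, then $\Lambda_n(h)\to\frac12\calD(h^S)$ and $s_n(h)^2\to\calD(h^S)$.
\item If $\flux h\in\Z^d$, then for each $f\in C^\infty(\hC)$,
\[
\Lambda_n(f+h)-\Lambda_n(f)-\Lambda_n(h)\to\calD(h^S,f^S).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $h=u+g+r$ as in Theorem \ref{approx}, with $u\in\calU_0$ in case (i) and $u\in\calU_\Z$ in case (ii). Localization gives $s_n(g)^2\le\tr(g^2P)\to0$. Hence $\limsup s_n(h-u)\le\eps$. By Lemma \ref{tilt}(iii), replacing $h$ by $u$ changes the left-hand sides by $O(\eps)$ for large $n$. By \eqref{close} and \eqref{dir}, it changes the right-hand sides by $O(\eps)$. For $u$ the assertions are \eqref{gauss0} and \eqref{shift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{master}(i) to $h=tf$ for $t\in\R$.
\end{proof}

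\begin{proof}[Proof of Theorem \ref{weak}]
Write $f=u_k+g_k+r_k$ with $u_k\in\calU_0$, $g_k\in\calC$ and $\|r_k\|_*<1/k$. By \eqref{close}, $g_k\to f-f^S$ uniformly and in the Dirichlet norm. For $g\in\calC$ we have $\calD(u_k,g)=0$, so \eqref{gauss0} and \eqref{shift} give
\begin{equation}\label{fact}
\Lambda_n(tu_k+g)-\Lambda_n(g)\to\tfrac12t^2\calD(u_k).
\end{equation}
Together with Lemma \ref{tilt}(iii), this proves \eqref{indep}.

Suppose now that the particles outside $S$ converge to $\Xi$. For $g\in\calC$ the variables $X_n(g)$ then converge in distribution. Their variances are bounded, so their expectations converge too. Thus $\fluct_ng$ converges to the centered sum $Y(g)$ of $g$ over $\Xi$. The Laplace transforms converge as well, since $\Lambda_n(tg)$ is bounded for each $t$. By \eqref{fact}, the pair $(\fluct_nu_k,\fluct_ng_k)$ converges to $(Z_k,Y(g_k))$, where $Z_k$ is centered normal with variance $\calD(u_k)$ and is independent of $\Xi$. Moreover,
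\[
\big(\Var Y(g_k-g_l)\big)^{1/2}\le\limsup_{n\to\infty}s_n(g_k-g_l)\le\calD(u_k-u_l)^{1/2}+\frac1k+\frac1l .
\]
So $Y(g_k)$ converges in $L^2$ to a limit $Y(f)$. Since $\limsup_ns_n(r_k)\le1/k$, the theorem follows on letting $k\to\infty$.
\end{proof}

\subsection{Several components}

\begin{proof}[Proof of Theorem \ref{several}]
For $t\in\R^d$ write $t\cdot e=\sum t_je_j$. By localization, the vector $(X_n(e_j))_{j=1}^d$ equals $N$, and has coordinate sum $n$, with probability tending to $1$. Choose $y_n\in\Z^d$ with coordinate sum $n$, at a bounded distance from the expectation of this vector. By Lemmas \ref{tilt} and \ref{apriori}, $\Lambda_n(t\cdot e)$ is bounded for each $t$. Hence every subsequence has a further subsequence along which $N-y_n$ converges to a law $\pi$ on the lattice $\Z^d\cap H$, and along which
\[
\E\exp\big\{X_n(t\cdot e)-t\cdot y_n\big\}\to\hat\pi(t):=\sum_\nu e^{t\cdot\nu}\pi(\nu),\qquad t\in\R^d.
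\]

Let $b\in\Z^d\cap H$ and $\mu=\Gamma^{-1}b$. Then $h=\mu\cdot e$ has flux $b$. Lemma \ref{master}(ii) with $f=t\cdot e$ gives
\[
\hat\pi(t+\mu)=\hat\pi(t)\,\hat\pi(\mu)\,e^{t\cdot b},\qquad t\in\R^d.
\]
By uniqueness for the Laplace transform,
\[
e^{\mu\cdot\nu}\pi(\nu)=\hat\pi(\mu)\,\pi(\nu-b)
\]
for all lattice points $\nu$ and $b$. It follows that $\pi$ is positive everywhere. It also follows that the function $q(\nu)=\log\pi(\nu)+\frac12\nu\cdot\Gamma^{-1}\nu$ has increments $q(\nu)-q(\nu-b)$ which do not depend on $\nu$. So $q$ is affine, and $\pi$ is a discrete Gaussian law with quadratic form $\Gamma^{-1}$ and some center in $H$.

On a lattice, weak convergence implies convergence in total variation. The distance from the law of $N$ to the family of laws in (i) therefore tends to zero along a subsequence of every subsequence. This proves (i).

For (ii), note that $\flux f_0=0$ and $\calD(f_0^S)=\calD(f^S)-\lambda\cdot\Gamma\lambda$. Asymptotic normality follows from Lemma \ref{master}(i). By Lemma \ref{master}(ii),
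\[
\Lambda_n(\tau f_0+t\cdot e)-\Lambda_n(\tau f_0)-\Lambda_n(t\cdot e)\to0,\qquad \tau\in\R,\ t\in\R^d,
\]
which gives the asymptotic independence.
\end{proof}

\subsection{Berezin measures}

\begin{proof}[Proof of Theorem \ref{berezin}]
Let $f\in C^\infty(\hC)$. We must show that $B_{n,a}(f)\to f^S(a)$. Put $\ell=\ell_1$, and let $L_a=\log|\zeta-a|^2$ for finite $a$ and $L_\infty=0$. Let $\E'$ refer to $n-1$ particles in the potential $W_n-L_a$. This ensemble corresponds to the subspace of $\calP_n$ consisting of the polynomials which vanish at $a$, or to $\calP_{n-1}$ if $a=\infty$. Hence
\[
B_{n,a}(f)=\E X(f)-\E'X(f).
\]

The function $v=L_a-\ell$ is smooth on $\hC\setminus\{a\}$ and tends to $-\infty$ at $a$. By truncation we find $h\in C^\infty(\hC)$ such that $h\ge v$ everywhere and $h=v$ near $S$. We pass from $\E$ to $\E'$ in three steps.

First, $\E X(f)-\E^\ell X(f)\to\int f\Lap\ell\,dA$ by Theorem \ref{insert}. Taking $f\in\calC$ here, we see that the ensemble $\E^\ell$ is localized.

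Second, we apply Theorem \ref{main}, in polarized form, to the tilts of $\E^\ell$ by $th$. By Lemma \ref{tilt}(ii), $\E^{\ell+h}X(f)-\E^\ell X(f)\to\calD(h^S,f^S)$.

Third, the law $\E'$ has density proportional to $e^{X(v-h)}$ with respect to $\E^{\ell+h}$. This function is at most $1$, and by localization it equals $1$ with probability tending to $1$. The variance of $X(f)$ under $\E^{\ell+h}$ is bounded, so the Cauchy--Schwarz inequality gives $\E'X(f)-\E^{\ell+h}X(f)\to0$.

Summing up,
\[
B_{n,a}(f)\to\int f^S\Lap\ell\,dA-\calD(h^S,f^S).
\]
If $f^S$ is replaced by a function $u\in\calU$, the right-hand side becomes
\[
\int u\Lap\ell\,dA+\int(L_a-\ell)\Lap u\,dA=u(a).
\]
Here we used that $\int L_a\Lap u\,dA=u(a)-u(\infty)$ and $\int\ell\,\Lap u\,dA=\int u\Lap\ell\,dA-u(\infty)$. By \eqref{close} we can let $u\to f^S$, and the theorem follows.
\end{proof}

\section{Summary and outlook}

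The limiting fluctuations of a localized determinantal Coulomb gas depend only on the droplet as a set, and on the center of a discrete Gaussian law if the droplet is disconnected. The proof rests on the response to charges in the bulk and on the finite rank estimate in Lemma \ref{sweep}. Neither requires any knowledge of the edge.

We have centered the linear statistics at their expectations, which is natural in this generality. The expectations do depend on the confinement, and we have not determined them, nor the centers $x_n$ in Theorem \ref{several}. For a smooth, connected droplet in the scale of \cite{AKS}, a computation in the Ginibre case suggests that the limit of $\E X_n(f)-n\int_Sf\Lap Q\,dA$ differs from its free boundary value by
\[
\log\frac{1+\param^{-1/2}}2\,\int_S\Lap f\,dA.
\]
We leave this as a conjecture.

At other temperatures, the finite rank structure and the sign of the covariance in \eqref{cov} are no longer available to us. It would be interesting to know whether the fluctuations at a hard edge remain Gaussian at low temperature.

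\begin{thebibliography}{99}

\bibitem{ACC} Y. Ameur, C. Charlier, J. Cronvall, \emph{The two-dimensional Coulomb gas: fluctuations through a spectral gap}, Arch. Ration. Mech. Anal. 249 (2025), 63.

\bibitem{AC1} Y. Ameur, J. Cronvall, \emph{Szeg\H{o} type asymptotics for the reproducing kernel in spaces of full-plane weighted polynomials}, Comm. Math. Phys. 398 (2023).

\bibitem{AC2} Y. Ameur, J. Cronvall, \emph{On fluctuations of Coulomb systems and universality of the Heine distribution}, arXiv:2411.10288.

\bibitem{AHM1} Y. Ameur, H. Hedenmalm, N. Makarov, \emph{Berezin transform in polynomial Bergman spaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{AHM2} Y. Ameur, H. Hedenmalm, N. Makarov, \emph{Fluctuations of eigenvalues of random normal matrices}, Duke Math. J. 159 (2011).

\bibitem{AHM3} Y. Ameur, H. Hedenmalm, N. Makarov, \emph{Random normal matrices and Ward identities}, Ann. Probab. 43 (2015).

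\bibitem{AKMW} Y. Ameur, N.-G. Kang, N. Makarov, A. Wennman, \emph{Scaling limits of random normal matrix processes at singular boundary points}, arXiv:1510.08723.

\bibitem{AKS} Y. Ameur, N.-G. Kang, S.-M. Seo, \emph{On boundary confinements for the Coulomb gas}, arXiv:1909.12403.

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, \emph{The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem{Be} R. J. Berman, \emph{Determinantal point processes and fermions on polarized complex manifolds: bulk universality}, arXiv:0811.3341.

\bibitem{BD} J. Breuer, M. Duits, \emph{Central limit theorems for biorthogonal ensembles and asymptotics of recurrence coefficients}, J. Amer. Math. Soc. 30 (2017).

\bibitem{BG} R. Butez, D. Garc\'ia-Zelada, \emph{Extremal particles of two-dimensional Coulomb gases and random polynomials on a positive background}, arXiv:1811.12225.

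\bibitem{BGNW} R. Butez, D. Garc\'ia-Zelada, A. Nishry, A. Wennman, \emph{Universality for outliers in weakly confined Coulomb-type systems}, arXiv:2104.03959.

\bibitem{CW} J. Cronvall, A. Wennman, \emph{A direct approach to soft and hard edge universality for random normal matrices}, arXiv:2511.18628.

\bibitem{FE} \emph{Free energy expansion for determinantal Coulomb gases with general external potentials}, preprint, arXiv:2612.34400.

\bibitem{HW1} H. Hedenmalm, A. Wennman, \emph{Planar orthogonal polynomials and boundary universality in the random normal matrix model}, Acta Math. 227 (2021).

\bibitem{HW2} H. Hedenmalm, A. Wennman, \emph{Off-spectral analysis of Bergman kernels}, Comm. Math. Phys. 373 (2020).

\bibitem{Ho} L. H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.

\bibitem{Ja} B. Jancovici, \emph{Classical Coulomb systems: screening and correlations revisited}, J. Stat. Phys. 80 (1995).

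\bibitem{Jo} K. Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math. J. 91 (1998).

\bibitem{LS} T. Lebl\'e, S. Serfaty, \emph{Fluctuations of two dimensional Coulomb gases}, Geom. Funct. Anal. 28 (2018).

\bibitem{Ra} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem{RV} B. Rider, B. Vir\'ag, \emph{The noise in the circular law and the Gaussian free field}, Int. Math. Res. Not. (2007).

\bibitem{Sa} M. Sakai, \emph{Regularity of a boundary having a Schwarz function}, Acta Math. 166 (1991).

\bibitem{Sh} M. Shcherbina, \emph{Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime}, J. Stat. Phys. 151 (2013).

\end{thebibliography}

\end{document}
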